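\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\s}{\sigma}
\newcommand{\Sg}{\Sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[Surface bundles with large signature]
{Surface bundles over surfaces with large signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R22, 57K20; Secondary 57K43, 14D06, 20F36}
\keywords{Surface bundles, signature, mapping class groups, branched covers.}

\maketitle

\section{Introduction}

F. Catanese and S. Rollenske \cite{cr} constructed surface bundles over
surfaces whose signature $\s$ is $2/9$ of their Euler characteristic $\chi$.
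(In such statements the fiber $\Sg_g$ and the base $\Sg_h$ are closed oriented
surfaces of genus at least $2$, so that $\chi=4(g-1)(h-1)>0$.) Their examples
are complex surfaces of slope $c_1^2/c_2=2+3\s/\chi=8/3$, and they come from a
refinement of the construction of M. Atiyah \cite{a} and K. Kodaira \cite{kod}.
It has been an open problem whether the slope of a surface bundle can be larger
(see \cite{cr} and the survey \cite{c}). To our knowledge, no better example has
been found, holomorphic or not. In the other direction, D. Kotschick \cite{ko1}
proved that $|\s|\leq\chi/2$, and U. Hamenst\"adt \cite{h} obtained
$|\s|\leq\chi/3$.

In this paper, we show that smooth surface bundles do go beyond the slope $8/3$,
and that they come arbitrarily close to the slope $17/6$. Our main result is the
following.

\begin{theorem}\label{main}
There is a constant $C$ such that, for every $g\geq2$ and every rational number
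$r$ with
\[
|r|<\frac5{18}-C\,\frac{\log g}{g},
\]
some $\Sg_g$-bundle $E$ over a closed surface has $\s(E)=r\chi(E)$. In
particular, every rational number in $(-5/18,5/18)$ is the ratio $\s/\chi$ of a
surface bundle over a surface.
\end{theorem}

The fiber genus does not have to be very large for the ratio to exceed
$2/9=52/234$.

\begin{theorem}\label{nineteen}
For every rational number $r$ with $|r|<55/234$, some $\Sg_{19}$-bundle $E$ over
a closed surface has $\s(E)=r\chi(E)$.
\end{theorem}

Theorem \ref{main} also bears on a problem of G. Mess
\cite[Problem 2.18]{ki}. For $g\geq3$, let $h_g(n)$ be the least base genus of a
$\Sg_g$-bundle of signature $4n$. Mess asked for the value of
$G_g=\lim_{n\to\infty}h_g(n)/n$. H. Endo, M. Korkmaz, Kotschick, B. Ozbagci and
A. Stipsicz \cite{ekkos} showed that $G_g\leq16/(g-2)$, and J. Bryan and
R. Donagi \cite{bd} showed that $G_g\leq6/(g-2)$ for even $g$. The examples of
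\cite{cr} give $G_g\leq9/(2(g-1))$ for special values of $g$, and the inequality
of \cite{h} gives $G_g\geq3/(g-1)$. We obtain the following bound.

\begin{corollary}\label{mess}
$G_g\leq\dfrac{18}{5g}+O\Bigl(\dfrac{\log g}{g^2}\Bigr)$.
\end{corollary}

See \cite{bk} for the related problem of finding bundles of nonzero signature
with small fiber and base, and \cite{bss} for Lefschetz fibrations, with singular
fibers, on the line $c_1^2=3c_2$.

Our construction resembles the method of Korkmaz \cite{k}. He factors the half twist
$\Delta$ in a braid group, observes that $\Delta^2$ is trivial on the sphere, and
carries this relation to a relation among Dehn twists on the double branched
cover. He then assembles $4$-manifolds from conjugates of it. We work
with a factorization of $\Delta^2$ on three strings, and we use covers whose
branching order is three and whose degree is large. The lifted relation has
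large signature. Moreover, the curves unwrap in the cover, so that the relation
contains very few Dehn twists in proportion to the genus. We remove these twists
with conjugates of a second relation, applied on many disjoint subsurfaces at
once. The cost of the removal becomes negligible as the genus grows.

Several ingredients are due to others. Covers of the plane branched along line
arrangements were studied by F. Hirzebruch \cite{hi}. The families of curves in
Section \ref{braid} cover Teichm\"uller curves of quadratic differentials with
simple zeros, and our identity (\ref{kappa}) is a case of known formulas for such
curves \cite{cm,ekz}; we prove it directly. Removing singular fibers by means of
commutator relations is the method of \cite{ekkos}. The use of disjoint
subsurfaces to shorten products of commutators is taken from \cite{ko2}.

In the last section, we give explicit estimates for the fiber genera $9q+1$ and
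deduce Theorem \ref{nineteen}.

\section{Braid groups and branched covers}\label{braid}

Let $\s_1,\s_2$ be the standard generators of the braid group on three strings,
and let $\Delta=\s_1\s_2\s_1$. The braid relation gives
\begin{equation}\label{rel}
\Delta^2=\s_1^2\cdot\s_2\s_1^2\s_2^{-1}\cdot\s_2^2 .
\end{equation}
Each of the three factors on the right is a Dehn twist about a curve enclosing
two marked points. On the sphere with four marked points $\Delta^2$ is trivial,
and (\ref{rel}) becomes the monodromy of a pencil of conics. We lift the relation
by taking covers of this pencil.

Let $X$ be the blow-up of $\CP^2$ at four points in general position, and let
$f:X\to\CP^1$ be the fibration by the conics through these points. The
exceptional curves $S_1,\ldots,S_4$ are disjoint sections of square $-1$. There
are three singular fibers $F_1,F_2,F_3$. Each consists of two spheres crossing at
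one node, and each of these spheres meets two of the sections. If $\ell$ is the
class of a line, then a fiber has class $F=2\ell-\sum S_i$, and
$K_X=-3\ell+\sum S_i$. Let us put
\begin{equation}\label{L}
L=K_X+2F+\tfrac23\sum S_i=\ell-\tfrac13\sum S_i,
\qquad\text{so that}\qquad L^2=\tfrac59 .
\end{equation}

We regard a smooth fiber as a sphere with four cone points of order $3$. Its
orbifold fundamental group is the Fuchsian group
\[
\Lambda=\langle s_1,s_2,s_3,s_4\mid s_1^3=s_2^3=s_3^3=s_4^3=s_1s_2s_3s_4=1\rangle,
\]
and its orbifold Euler characteristic is $-2/3$. Every element of finite order in
$\Lambda$ is conjugate to a power of some $s_i$. Let $\Lambda_1$ be the
commutator subgroup. Any three of the $s_i$ form a basis of
$\Lambda/\Lambda_1\cong\Z_3^3$. Hence $\Lambda_1$ is torsion free, and it is the
fundamental group of a closed surface $\Sg$ of genus $10$ which covers the sphere
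with degree $27$.

\begin{lemma}\label{nine}
Let $u$ be a simple closed curve on the sphere with two cone points on each side.
The preimage of $u$ in $\Sg$ consists of nine nonseparating curves, each of which
covers $u$ with degree $3$.
\end{lemma}

\begin{proof}
The image of $u$ in $\Z_3^3$ has order $3$, so there are nine curves of degree
$3$. The orbifold group of either side of $u$ maps onto a subgroup of order $9$,
so each side has three components above it. The dual graph of the nine curves is
therefore a connected graph with six vertices and nine edges. Some edge lies on a
cycle. Since the deck group is transitive on the edges, every edge does.
\end{proof}

For an integer $q\geq1$, let $\A_q$ be the set of epimorphisms
$\alpha:H_1(\Sg;\Z)\to\Z_q$. For a primitive class $c$, let $e(\alpha,c)$ denote
the order of $\alpha(c)$, and let us define
\[
\theta_q=\frac1{|\A_q|}\sum_{\alpha\in\A_q}\frac1{e(\alpha,c)^2}.
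\]
This number does not depend on $c$, because the automorphisms of $\Z^{20}$ are
transitive on primitive vectors.

\begin{lemma}\label{theta}
We have $\theta_1=1$, $\theta_2<5/8$, and $\theta_q\leq2(1+\log q)/q$ for all $q$.
\end{lemma}

\begin{proof}
The first statement is clear. If $q=2$, then $\alpha(c)=0$ for $2^{19}-1$ of the
$2^{20}-1$ epimorphisms. This is less than half of them, so
$\theta_2<\frac12+\frac12\cdot\frac14$.

In general, the proportion of the homomorphisms $\Z^{20}\to\Z_q$ that are not
onto is at most $\sum_{p\text{ prime}}p^{-20}<1/2$. Thus each value of
$\alpha(c)$ is taken by a proportion at most $2/q$ of $\A_q$. As $\Z_q$ has at
most $e$ elements of order $e$, we get
$\theta_q\leq(2/q)\sum_{e\mid q}1/e\leq2(1+\log q)/q$.
\end{proof}

We can now describe the lifts of the relation (\ref{rel}).

\begin{theorem}\label{lift}
Let $q\geq1$ and $G=9q+1$. For arbitrarily large integers $k$, there exist an
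integer $D\geq k$ and a holomorphic fibration $Z\to B$ of a smooth projective
surface by curves of genus $G$ with the following properties.
\begin{enumerate}
\item[$(a)$] There are $s=3D/k$ singular fibers, all reduced and nodal. The genus
$h$ of $B$ satisfies $2h-2+s=D$.
\item[$(b)$] The monodromy around each singular fiber is a product of positive
powers of the Dehn twists about at most $9q$ disjoint nonseparating curves. The
sum $\delta$ of the exponents, taken over all singular fibers, satisfies
$\delta\leq\theta_q(G-1)D$.
\item[$(c)$] There is a section of square $-D/3$.
\item[$(d)$] The complement $Z^\circ$ of fibered neighborhoods of the singular
fibers satisfies
\[
3\s(Z^\circ)\geq\tfrac53(G-1)D+\delta-27qs.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the covers.}
Let $P\subset\CP^1$ be the set of regular values of $f$, let $\Phi=\pi_1(P)$, and
let $U=f^{-1}(P)\setminus\bigcup S_i$. Then $U\to P$ is a bundle of four times
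punctured spheres. Its monodromy preserves the conjugacy class of the loop around
each puncture. Killing the cubes of these loops therefore gives a quotient
$\Gamma$ of $\pi_1(U)$ and an exact sequence
\[
1\to\Lambda\to\Gamma\to\Phi\to1 .
\]
The normal bundle of $S_4$ is trivial over $P$. We push $S_4$ slightly off itself
to get a continuous section of $U\to P$. Let $\tau:\Phi\to\Gamma$ be the resulting
splitting.

Let $\Lambda_q$ be the kernel of $\Lambda_1\to H_1(\Sg;\Z_q)$. It is a
characteristic subgroup of finite index in $\Lambda$. Let $K_0\subset\Phi$ be the
kernel of the action of $\Phi$ on $\Lambda/\Lambda_q$ through $\tau$. Then
$N_0=\Lambda_q\tau(K_0)$ is normal of finite index in $\Gamma$. We take for $k$
any multiple of this index, and we set
\[
K=K_0\cap\ker\bigl(\Phi\to H_1(P;\Z_k)\bigr),\qquad
N=\Lambda_q\tau(K),\qquad D=[\Phi:K].
\]
The subgroup $N$ is the intersection of $N_0$ with the kernel of
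$\Gamma\to H_1(P;\Z_k)$. So it is normal, and it contains the $k$th power of every
element of $\Gamma$. It follows that the loop around each puncture of $P$ has
order exactly $k$ in $\Phi/K$. In particular, $D\geq k$. Let $B\to\CP^1$ be the
branched cover defined by $K$. It has $s=3D/k$ points above the three critical
values, and the complement of these points has Euler characteristic $-D$.

For $\alpha\in\A_q$, let $\Lambda_\alpha\subset\Lambda_1$ be the kernel of
$\alpha$, and let $\Gamma_\alpha=\Lambda_\alpha\tau(K)$. This is a subgroup,
because $K$ acts trivially on $\Lambda/\Lambda_q$. It is normal in
$\Gamma_1=\Lambda_1\tau(K)$, with quotient $\Z_q$, and it has index $27qD$ in
$\Gamma$. The corresponding cover of $U$ extends uniquely to a finite map
$p:Y\to X$ from a normal projective surface $Y=Y_\alpha$, and $f\circ p$ factors
through a map $Y\to B$. The general fiber of $Y\to B$ is the $q$-fold cyclic
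cover of $\Sg$ defined by $\alpha$. Its genus is $G$. We also write $Y_1$ for the
surface defined in the same way by $\Gamma_1$.

\smallskip
\emph{Step 2: local models.}
The divisor $X\setminus U$ has normal crossings. Near any of its points, the local
fundamental group of $U$ is $\Z$ or $\Z^2$, generated by meridians. A local branch
of $Y$ is determined by the subgroup $M$ of those elements which map into a
certain conjugate $\Gamma'$ of $\Gamma_\alpha$. Three facts determine $M$. First,
$\Gamma'$ contains all $k$th powers. Second, $\Gamma'$ maps onto $K$, so an
element of $M$ winds around a critical value of $f$ a multiple of $k$ times.
Third, $\Gamma'\cap\Lambda$ lies in $\Lambda_1$, so it is torsion free.

Let $\mu$ and $v$ denote meridians of $S_i$ and $F_j$. At a point lying only on
$S_i$, we get $M=\langle3\mu\rangle$. At a smooth point of $F_j$ off the sections,
we get $M=\langle kv\rangle$. At a point of $S_i\cap F_j$, we get
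$M=\langle3\mu,kv\rangle$. In all three cases $Y$ is smooth and $Y\to B$ is a
submersion.

At a node of $F_j$, choose coordinates in which $f$ is $t=zw$. Let $v,v'$ be the
meridians of the two branches, so that $u=v-v'$ is the vanishing cycle. If
$au+bv\in M$, then $k$ divides $b$. Hence $bv\in M$ and $au\in M$. Therefore
$M=\langle mu,kv\rangle$, where $m$ is the degree of the corresponding lift of $u$
to a nearby fiber of $Y$. Note that $m$ divides $k$. The branch of $Y$ is thus
\[
z'w'=(t')^{k/m},\qquad z=(z')^m,\quad w=(w')^m,\quad t=(t')^k,
\]
where $t'$ is a local coordinate on $B$. This is a singularity of type
$A_{k/m-1}$, or a smooth point if $m=k$. Let $Z\to Y$ be the minimal resolution.
It replaces this point by a chain of $k/m-1$ spheres of square $-2$, and the
resulting fiber is reduced, with $k/m$ nodes on the chain. The local monodromy is
the $(k/m)$th power of the Dehn twist about the lift of $u$. This proves $(a)$ for
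every $\alpha$, and it shows that $\delta$ is the total number of nodes.

\smallskip
\emph{Step 3: the number of twists.}
By Lemma \ref{nine}, each of the $s$ singular fibers of $Y_1$ has nine vanishing
cycles, all nonseparating and of degree $3$ over $u$. We transport them to the
reference fiber $\Sg$ along paths in $B$ chosen independently of $\alpha$. Let $c$
be one of these $9s$ curves, and let $e=e(\alpha,c)$. In a fiber of $Y_\alpha$ it
has $q/e$ lifts, each with $m=3e$. These lifts are nonseparating, since they
project to a nonzero multiple of the homology class of $c$. Together they
contribute $qk/(3e^2)$ to $\delta$. The average of $\delta$ over
$\alpha\in\A_q$ is therefore
\[
9s\cdot\frac{qk}{3}\,\theta_q=9qD\,\theta_q=\theta_q(G-1)D.
\]
We fix an $\alpha$ for which $\delta$ does not exceed this average. Then $(b)$
holds.

\smallskip
\emph{Step 4: the section.}
By Step 2, the curve $p^{-1}(S_4)$ is smooth, it lies in the smooth part of $Y$,
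and it is an unbranched cover of $B$. Since $\tau(K)\subset\Gamma_\alpha$, the
push-off of $S_4$ lifts to a section of $Y$ over the regular values in $B$. Hence
some component $R$ of $p^{-1}(S_4)$ has degree one over $B$. As $p$ has
ramification index $3$ along $R$, the projection formula gives
$3R^2=R\cdot p^*S_4=D\,S_4^2=-D$. This proves $(c)$.

\smallskip
\emph{Step 5: the signature.}
The ramification formula gives
\[
K_Y=p^*\Bigl(K_X+\tfrac23\sum S_i+\bigl(1-\tfrac1k\bigr)\sum F_j\Bigr).
\]
The pullback of $K_B$ to $Y$ is numerically equal to
$p^*\bigl((-2+3(1-\frac1k))F\bigr)$. So the relative canonical class of $Y\to B$
is $p^*L$. The resolution $Z\to Y$ is crepant, and (\ref{L}) yields
\begin{equation}\label{kappa}
K_{Z/B}^2=27qD\cdot\tfrac59=\tfrac53(G-1)D.
\end{equation}
Now $K_Z^2=K_{Z/B}^2+8(G-1)(h-1)$ and $\chi(Z)=4(G-1)(h-1)+\delta$. Thus
\[
3\s(Z)=K_Z^2-2\chi(Z)=\tfrac53(G-1)D-2\delta.
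\]
By Zariski's lemma \cite[III.8.2]{bhpv}, a neighborhood of a singular fiber with
$n$ components has signature $-(n-1)$. The number $n-1$ is at least the number of
exceptional spheres in that fiber, and there are at least $\delta-9qs$ exceptional
spheres altogether. Novikov additivity gives
$\s(Z^\circ)\geq\s(Z)+\delta-9qs$, and $(d)$ follows.
\end{proof}

\section{Mapping class groups}\label{mcg}

Let $M_g$ be the mapping class group of $\Sg_g$, and let $t_c$ denote the right
Dehn twist about a curve $c$. If $g\geq3$, then $M_g$ is perfect, and so is the
mapping class group of a genus-$g$ surface with one boundary component
\cite[Section 5.1]{fm}.

We use the following standard facts. If $f_1\cdots f_n$ is a product of $b$
commutators in $M_g$, then there is a $\Sg_g$-bundle over a surface of genus $b$
with $n$ boundary circles whose boundary monodromies are $f_1,\ldots,f_n$. Two
bundles can be glued along boundary circles if the monodromy of one is conjugate
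to the inverse of the monodromy of the other, and the signatures then add.
Reversing the orientation of the base inverts the boundary monodromies and
changes the sign of the signature.

Let $E$ be a $\Sg_g$-bundle over a compact connected oriented surface $S$, and
let $V$ be the local system with stalk $H^1(\Sg_g;\R)$. By a theorem of W. Meyer
\cite{m}, $\s(E)$ is, up to a universal sign, the signature of the cup product
form on $H^1(S,\partial S;V)$. In particular, the signature does not change when a
constant symplectic local system is added to $V$ as an orthogonal summand.

\begin{lemma}\label{meyer}
Suppose that $S$ has $n\geq1$ boundary circles.
\begin{enumerate}
\item[$(a)$] We have $|\s(E)|\leq2g\,b_1(S)$.
\item[$(b)$] If the monodromy preserves a Lagrangian subspace $W$ of
$H^1(\Sg_g;\R)$, then $|\s(E)|\leq2g(n+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $H=H^1(S,\partial S;V)$ is isomorphic to $H_1(S;V)$, and $S$ is homotopy
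equivalent to a wedge of $b_1(S)$ circles. Hence $\dim H\leq2g\,b_1(S)$, which
proves $(a)$.

For $(b)$, the space $I=H^1(S,\partial S;W)$ injects into $H$, because the group
$H^0(S,\partial S;V/W)$ vanishes. It is isotropic, and its dimension is at least
$-g\chi(S)=g(b_1(S)-1)$. The radical of the form is the kernel of
$H\to H^1(S;V)$, so its dimension $\nu$ is at most
$\dim H^0(\partial S;V)\leq2gn$. Therefore
\[
|\s(E)|\leq\dim H-2\dim I+\nu\leq2g+2gn. \qedhere
\]
\end{proof}

\begin{lemma}\label{separating}
There is a constant $C_0$ with the following property. Let $g\geq13$, and let $d$
be a curve bounding a subsurface of $\Sg_g$ of genus $j$, where $3\leq j\leq11$.
Then for every integer $n$, the element $t_d^n$ is a product of at most
$C_0(|n|/g+g)$ commutators.
\end{lemma}

\begin{proof}
By perfectness, $t_d$ is a product of $b$ commutators of mapping classes
supported in the subsurface, where $b$ can be chosen independently of $g$ and
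$j$. Let $l=\lfloor g/j\rfloor$, so that $g/22\leq l\leq g$. Choose $l$ disjoint
subsurfaces of genus $j$ with boundaries $d_1=d,d_2,\ldots,d_l$. Mapping classes
supported in different subsurfaces commute. Hence $T=t_{d_1}\cdots t_{d_l}$ is
also a product of $b$ commutators.

We may assume that $n\geq0$. Write $n=lm+\rho$ with $0\leq\rho<l$. Then
\[
t_d^n=T^m\,t_d^{\rho}\prod_{i=2}^l t_d^mt_{d_i}^{-m}.
\]
Each factor $t_d^mt_{d_i}^{-m}$ is a commutator, since $t_{d_i}$ is conjugate to
$t_d$. The total number of commutators is at most $bn/l+(b+1)l$.
\end{proof}

For nonseparating curves we need a version which also keeps the signature small.

\begin{theorem}\label{fill}
For every $g\geq3$, there is a constant $A_g$ with the following property. Let
$T=t_{c_1}^{n_1}\cdots t_{c_r}^{n_r}$, where the curves $c_i$ are nonseparating
and $N=\sum n_i\geq0$. Then each of $T$ and $T^{-1}$ is the boundary monodromy of
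a $\Sg_g$-bundle $E$ over a surface of genus $b$ with one boundary circle, where
\[
b\leq\frac N{2g-2}+A_g(r+1)\qquad\text{and}\qquad|\s(E)|\leq A_g(r+1).
\]
\end{theorem}

\begin{proof}
By reversing the orientation of the base, it is enough to treat $T^{-1}$. Fix a
nonseparating curve $c$. A power $\phi t_c^a\phi^{-1}$ of any nonseparating twist
is equal to $[\phi,t_c^a]\,t_c^a$. Moving the powers of $t_c$ to the right, we see
that a product of $\rho$ such powers with total exponent $a$ is $t_c^a$ times a
product of $\rho$ commutators. Since $M_g$ is perfect, we obtain:
\begin{quote}
$(*)$ if $|a|<2g$, then such a product is a product of at most $\rho+A'_g$
commutators, where $A'_g$ depends only on $g$.
\end{quote}
If $N<g-1$, the theorem follows from $(*)$ and Lemma \ref{meyer}$(a)$. Otherwise,
choose an odd integer $n\geq1$ with $0\leq N-(g-1)n<2(g-1)$.

Let us write $\Sg_g$ as a ring of $g-1$ four-holed spheres, each attached to the
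next along two circles. The complement of any one of them is connected. Hence the
$2g-2$ gluing circles are nonseparating, and so are the three curves
$x_i,y_i,z_i$ of the lantern relation in the $i$th sphere. (The lantern relation
is the framed form of (\ref{rel}).) Let $\xi,\eta,\zeta$ be the products of the
twists $t_{x_i},t_{y_i},t_{z_i}$, respectively, and let $\omega$ be the product of
the squares of the twists about the gluing circles. Multiplying the $g-1$ lantern
relations gives $\xi\eta\zeta=\omega$, and $\omega$ commutes with $\xi$, $\eta$
and $\zeta$.

Thus there is a bundle over a pair of pants with boundary monodromies $\xi$,
$\eta$ and $\zeta\omega^{-1}$. Consider the $n$-fold cyclic cover of the pair of
pants for which the three boundary circles map to $1,1,-2\in\Z_n$. Since $n$ is
odd, this cover has three boundary circles, and its genus is $(n-1)/2$. The
pullback $E_1$ of the bundle has boundary monodromies conjugate to $\xi^n$,
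$\eta^n$ and $\zeta^n\omega^{-n}$. All the curves above have algebraic
intersection number zero with one another. They lie in a Lagrangian subspace of
homology, which their twists preserve. By Lemma \ref{meyer}$(b)$, we have
$|\s(E_1)|\leq8g$.

The element $\xi^{-n}\cdot\eta^{-n}\cdot\omega^n\zeta^{-n}\cdot T^{-1}$ is a
product of $5(g-1)+r$ powers of nonseparating twists. Its total exponent is
\[
-3(g-1)n+4(g-1)n-N=(g-1)n-N .
\]
By $(*)$, there is a bundle $E_2$ over a surface of genus at most $5g+r+A'_g$ with
four boundary circles, whose boundary monodromies are the four factors displayed.
We glue $E_1$ to $E_2$ along three circles. The resulting bundle has boundary
monodromy $T^{-1}$, and the genus of its base is at most
$(n-1)/2+5g+r+A'_g+2$. Since $n\leq N/(g-1)$, this gives the bound on $b$. The
bound on the signature follows from Lemma \ref{meyer}$(a)$ applied to $E_2$.
\end{proof}

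\section{Genus-$g$ surface bundles with large signature}\label{large}

We first check that it suffices to find a single bundle with a large ratio.

\begin{lemma}\label{ratios}
Suppose that a $\Sg_g$-bundle over a closed surface has $\s/\chi=r_0>0$. Then
every rational number $r$ with $|r|\leq r_0$ is the ratio $\s/\chi$ of a
$\Sg_g$-bundle over a closed surface.
\end{lemma}

\begin{proof}
Let $h$ be the genus of the base, and let $r=(a/b)r_0$ with integers
$0<a\leq b$. Pull the bundle back to an unbranched cover of degree $a$, and take
the fiber sum with the product bundle over a surface of genus $(b-a)(h-1)$. This
multiplies $\s$ by $a$ and $\chi$ by $b$. Negative ratios are obtained by
reversing the orientation, and a product has ratio $0$.
\end{proof}

In the rest of the paper, $o(D)$ denotes a quantity whose ratio to $D$ tends to
$0$ as $k\to\infty$ with $g$ fixed. For example, constants depending only on $g$
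are $o(D)$, and so is $s=3D/k$. The constants implied by $O(\cdot)$ are absolute.

\begin{proof}[Proof of Theorem \ref{main}]
Since we are free to enlarge $C$, we may assume that $g$ is large, and in
particular that $g\geq13$. Write $g=G+j$ with $G=9q+1$, $q\geq1$ and
$3\leq j\leq11$. Let $Z\to B$ be the fibration of Theorem \ref{lift} for a large
value of $k$, and let $R$ be its section.

Let $B^*$ be obtained from $B$ by removing open discs around the $s$ critical
values and one more disc $B_0$ around a regular value. The restriction of $Z$ to
$B^*$ has signature $\s(Z^\circ)$. We trivialize the normal bundle of $R$ over
$B\setminus B_0$. Over $B^*$, we then replace a tubular neighborhood of $R$ by the
product of $B^*$ with a surface of genus $j$ with one boundary circle $d$. The
result is a $\Sg_g$-bundle $E^*\to B^*$. Its local system is that of $Z$ plus a
constant orthogonal summand. By Meyer's theorem and Theorem \ref{lift}$(d)$,
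\[
\s(E^*)=\s(Z^\circ)\geq\tfrac59(G-1)D-o(D).
\]

Along $s$ of the boundary circles, the monodromies of $E^*$ are the products of
twists in Theorem \ref{lift}$(b)$ or their inverses. The curves of these twists
are still nonseparating in $\Sg_g$. We close these circles with the bundles of
Theorem \ref{fill}. Each product has at most $9q$ factors, and $s=o(D)$. So the
bases of these bundles have total genus at most $\delta/(2g-2)+o(D)$, and their
total signature is $o(D)$.

Since $R^2=-D/3$, the monodromy along $\partial B_0$ is $t_d^{\pm D/3}$. By Lemma
\ref{separating}, we can close this circle with a bundle whose base has genus
$O(D/g)+o(D)$. By Lemma \ref{meyer}$(a)$, its signature is $O(D)+o(D)$.

We now have a $\Sg_g$-bundle $E$ over a closed surface. The genus of the base is
at least $h$, which is at least $2$ for $k>3$. Using $2h-2\leq D$ and
$\delta\leq\theta_q(g-1)D$, we find that
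\begin{align*}
\s(E)&\geq\bigl(\tfrac59\,g-O(1)\bigr)D-o(D),\\
\chi(E)&\leq(2g-2)\bigl(1+\theta_q+O(1/g)\bigr)D+o(D).
\end{align*}
As $q\geq g/21$, Lemma \ref{theta} gives $\theta_q=O((\log g)/g)$. For $k$
sufficiently large, it follows that
\[
\frac{\s(E)}{\chi(E)}\geq\frac5{18}-O\Bigl(\frac{\log g}g\Bigr).
\]
An application of Lemma \ref{ratios} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mess}]
Let $E$ be a $\Sg_g$-bundle over $\Sg_h$ with signature $4n>0$. Pulling it back to
unbranched covers of degree $m$ shows that $h_g(mn)\leq m(h-1)+1$. Hence
\[
G_g\leq\frac{h-1}n=\frac1{g-1}\cdot\frac{\chi(E)}{\s(E)},
\]
and the corollary follows from Theorem \ref{main}.
\end{proof}

\section{The bundles with fiber genus $9q+1$}\label{explicit}

When $g=9q+1$, there is no need to enlarge the fiber, and the estimate becomes
explicit.

\begin{theorem}\label{exact}
Let $q\geq1$ and $g=9q+1$. Every rational number $r$ with
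\[
|r|<\frac{5+3\theta_q}{18(1+\theta_q)}
\]
is the ratio $\s/\chi$ of a $\Sg_g$-bundle over a closed surface.
\end{theorem}

\begin{proof}
Let $Z\to B$ be as in Theorem \ref{lift}, and put $x=\delta/((g-1)D)$, so that
$0\leq x\leq\theta_q$. We close the $s$ boundary components of $Z^\circ$ with the
bundles of Theorem \ref{fill}. As before, this adds at most
$\delta/(2g-2)+o(D)$ to the genus of the base and changes the signature by $o(D)$.
The resulting bundle $E$ satisfies
\begin{align*}
\s(E)&\geq\tfrac13\bigl(\tfrac53+x\bigr)(g-1)D-o(D),\\
\chi(E)&\leq2(1+x)(g-1)D+o(D).
\end{align*}
Thus $\s(E)/\chi(E)$ is at least $(5+3x)/(18(1+x))$, up to an error that tends to
$0$ as $k\to\infty$. This function of $x$ is decreasing, and we conclude by Lemma
\ref{ratios}.
\end{proof}

For $q=1$ we have $\theta_1=1$, so bundles with fiber genus $10$ already come
arbitrarily close to the ratio $2/9$. For $q=2$ we have $\theta_2<5/8$ by Lemma
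\ref{theta}, and
\[
\frac{5+3\cdot\frac58}{18\,(1+\frac58)}=\frac{55}{234}.
\]
This proves Theorem \ref{nineteen}.

\begin{remarks}
(1) All of our bundles are symplectic, by a theorem of W. Thurston \cite{t}.
However, the pieces of Section \ref{mcg} are glued in smoothly, and we do not
obtain holomorphic bundles. The question of whether a Kodaira fibration can have
slope greater than $8/3$ is not answered here. Nor do we prove any new upper bound
for $\s/\chi$.

(2) The number $5/18$ arises as $L^2/(3L\cdot F)$. If the branching order $3$ is
replaced by $m\geq3$, then $L$ becomes $\ell-\frac1m\sum S_i$, and this quotient
becomes $(m+2)/(6m)$. So the order three is the best choice. For $m=2$, the order
used in \cite{k}, the covers of the sphere with four cone points are tori.
\end{remarks}

\end{document}
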